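\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A (= Theorem \ref{T:admissible} + Theorem \ref{T:hull})}
\newtheorem*{thmB}{Theorem B (= Corollary \ref{C:vanishing} + Corollary \ref{C:chow} + Corollary \ref{C:selfdual})}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
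\newcommand{\bG}{\mathbb{G}}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}

\title{Semiorthogonal Decompositions Generated by Schubert Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Bruhat decomposition gives bases of the Chow ring and the Grothendieck group of a flag variety. We determine how it lifts to the derived category, for every $G/P$ in every characteristic. The structure sheaves of a set of Schubert varieties generate an admissible subcategory if and only if the set is an order ideal for the left weak order, and this subcategory then has a full exceptional collection. For an arbitrary set of Schubert varieties we find the smallest admissible subcategory containing their structure sheaves. The proof combines a weight estimate along the Bruhat stratification with the symmetry of weights under the Weyl group.
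\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A classical way to compute the invariants of a variety is to cut it into affine cells. For a flag variety $X=G/P$ this is done by the Bruhat decomposition. The closures of the cells are the Schubert varieties. Their classes form a basis of the Chow ring, and their structure sheaves form a basis of the Grothendieck group.

In the bounded derived category $D(X)$, the counterpart of a basis is a full exceptional collection. Such collections were found by Beilinson \cite{Be} on projective spaces, and by Kapranov \cite{Ka} on quadrics and flag varieties of type $A$. Kuznetsov and Polishchuk \cite{KP} constructed collections of the expected length for the other classical groups. Existence for every $G/P$ was proved by Samokhin and van der Kallen \cite{SvdK}. It has long been expected that these collections should reflect the cell decomposition; one form of this expectation is a conjecture of Catanese, recorded in \cite{Boh}.

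\paragraph{Lifting the cell decomposition.} In the constructions above, the generators come from representation theory. In this paper we ask the direct question: \emph{which sets of Schubert varieties generate admissible subcategories of $D(X)$?}

There are two reasons to doubt that any interesting ones do. First, a proper Schubert variety moves in $X$, so its structure sheaf is never exceptional, and there are morphisms in both directions between different Schubert sheaves. Second, an admissible subcategory is stable under $G$, whereas the Schubert varieties depend on a Borel subgroup. Thus the usual filtration of $D(X)$ by supports is not admissible.

We filter in the opposite direction, starting from the largest Schubert varieties. The second difficulty then removes the first. Modulo the larger Schubert varieties, each Schubert sheaf becomes symmetric under the Weyl group. Localization shows that the weights of its self-extensions lie in a half-space, and the symmetry forces them onto the boundary of that half-space, where only the identity remains.

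\paragraph{Main results.} Let $W^P$ be the set of minimal length representatives of $W/W_P$. For $w\in W^P$, let $X^w$ be the Schubert variety of codimension $\ell(w)$, and let $X_w$ be the opposite one, of dimension $\ell(w)$. Write
\[
\cO^w=\cO_{X^w},\qquad \cO_w=\cO_{X_w},\qquad \cI_w=\cO_{X_w}(-\partial X_w).
\]
For $S\subset W^P$, let $\cF_S\subset D(X)$ be the triangulated subcategory generated by the $\cO^w$ with $w\in S$. The answer to our question is governed by the left weak order $\le_L$ rather than the Bruhat order.

\begin{thmA}
The category $\cF_S$ is admissible if and only if $S$ is an order ideal for $\le_L$. In that case it has a full exceptional collection of length $|S|$, and
\[
D(X)=\big\langle\, \cF_S,\ \langle \cI_v^\vee : v\notin S\rangle\,\big\rangle
\]
is a semiorthogonal decomposition. For an arbitrary $S$, there is a smallest admissible subcategory containing $\cF_S$. It is $\cF_U$, where $U$ is the order ideal generated by $S$.
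\end{thmA}

Theorem A has the following consequences. The first is a vanishing theorem for Schubert varieties in arbitrary relative position.

\begin{thmB}\leavevmode
\begin{enumerate}
\item We have $\RG(X,g_*\cO^w\otimes\cI_v)=0$ for every $g\in G$ if and only if $v\not\le_L w$.
\item The Schubert varieties determine a semiorthogonal decomposition $D(X)=\langle\cL_0,\dots,\cL_n\rangle$, where $n=\dim X$, with isomorphisms $K_0(\cL_j)\cong\CH^j(X)$.
\item Suppose $X=G/B$, and let $L$ be the square root of $\omega_X^{-1}$. For every order ideal $U$ of $(W,\le_L)$, we have $D(X)=\langle\cF_U,\ \cF_{w_0(W\setminus U)}\otimes L\rangle$.
\end{enumerate}
\end{thmB}

Taking $S=W^P$ in Theorem A gives a full exceptional collection on $G/P$. That such a collection exists is the theorem of \cite{SvdK}, and we claim only a short independent proof of it. The new statements are the admissibility of the categories $\cF_S$, their classification, and Theorem B. We do not prove that the exceptional objects are shifts of vector bundles, or that the collections are strong. In particular we do not settle Catanese's conjecture, or the conjecture in \cite{KP} that a full exceptional collection of vector bundles exists.

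\paragraph{Plan of the paper.} Section \ref{S:prelim} collects the facts we need about Schubert varieties and mutations. In Section \ref{S:weights} we bound the weights of extensions between Schubert sheaves. Section \ref{S:exceptional} is the core of the paper: there we combine this bound with the simple reflections to produce exceptional objects. The smallest admissible subcategory containing a Schubert sheaf is found in Section \ref{S:hulls}, which completes the proofs of Theorems A and B.

\paragraph{Future directions.}
\begin{enumerate}
\item \textbf{Vector bundles.} The exceptional objects of Section \ref{S:exceptional} are built from Schubert sheaves by an explicit sequence of mutations. It would be interesting to know when they are concentrated in one degree, and how they compare with the objects of \cite{SvdK}.
\item \textbf{Other cell decompositions.} Proposition \ref{P:localization} uses only a $\bG_m$-action with isolated fixed points. The symmetry of Section \ref{S:exceptional} has no evident analogue in that generality, and we do not know whether every smooth projective variety with such an action has a full exceptional collection.
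\end{enumerate}

\paragraph{Related work.} The closest work is that of Samokhin and van der Kallen \cite{SvdK}, extended to families of twisted flag varieties by Ananyevskiy and Samokhin \cite{AS}. Their decomposition is obtained from highest weight structures on the category of representations of a Borel subgroup, together with the Steinberg basis. We use neither of these. To our knowledge, the subcategories generated by the structure sheaves of Schubert varieties have not been determined before.

Several ingredients of our proof are known. The weight estimate is the argument behind Teleman's quantization theorem \cite{Te} and the window categories of \cite{HL,BFK}. The duality between the sheaves $\cO^v$ and $\cI_w$ appears in \cite{BL,GK}. Lemma \ref{L:reflection} is a sheaf-level form of the action of Demazure operators on equivariant $K$-theory, as in \cite{KK}. The stability of admissible subcategories under connected groups is due to Kawatani and Okawa \cite{KO}.

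\paragraph{Conventions and Notation.} We work over an algebraically closed field $k$ of any characteristic. The group $G$ is semisimple and simply connected, $T\subset B\subset P$ are a maximal torus, a Borel subgroup and a reduced parabolic subgroup, and $B^-$ is the opposite Borel subgroup. The simple reflections are $s_i$, and $P_i\supset B$ are the minimal parabolic subgroups. The Bruhat order is denoted by $\le$. Tensor products, duals and fibres $M|_z$ are derived. For a group $H$ acting on $X$, we write $D_H(X)$ for the bounded derived category of equivariant coherent sheaves. In a semiorthogonal decomposition, there are no morphisms from right to left.

\section{Preliminaries on Schubert Varieties and Mutations}\label{S:prelim}

\subsection{Schubert Varieties}

We identify $w\in W^P$ with the $T$-fixed point $wP$. The cells $C_w=BwP/P$ and $C^w=B^-wP/P$ have closures $X_w$ and $X^w$, and $\partial X_w=X_w\setminus C_w$. Unions of Schubert varieties carry the reduced structure.

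\begin{defn}
The \textbf{left weak order} $\le_L$ on $W^P$ is generated by the relations $v\le_L s_iv$, where $v$ and $s_iv$ lie in $W^P$ and $\ell(s_iv)=\ell(v)+1$. In this situation we say that $s_iv$ \textbf{covers} $v$. An \textbf{order ideal} is a subset closed under passing to smaller elements for $\le_L$.
\end{defn}

Given $w\in W^P$ and $i$, exactly one of the following holds: $s_iw$ covers $w$; or $w$ covers $s_iw$; or $s_iwP=wP$. In the last case $C_w$ is stable under $P_i$. If $w=s_iv$ covers $v$, then $C_v\cup C_w$ is a single $P_i$-orbit.

We use the following standard results. They apply to the $X^w$ as well, since these are translates of $B$-stable Schubert varieties.

\begin{thm}\label{T:facts}\leavevmode
\begin{enumerate}
\item \cite[Sections 2.2 and 3.3]{BK} The Bott--Samelson resolution $f:Z\to X_w$ attached to a reduced word for $w$ is a $B$-equivariant morphism from a smooth closed subvariety of $(G/B)^{\ell(w)}$. It is an isomorphism over $C_w$, and $Rf_*\cO_Z=\cO_w$.
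\item \cite[Sections 1.2 and 2.2]{BK} The scheme-theoretic intersection of two unions of Schubert varieties $X_w$ is reduced.
\item \cite{Ra}, \cite[Section 3.4]{BK} If $P=B$, then $X_w$ is Cohen--Macaulay and $\omega_{X_w}\cong\cI_w\otimes L^{-1}$, where $L^{2}\cong\omega_X^{-1}$.
\end{enumerate}
\end{thm}

\begin{lem}\label{L:filtration}
Let $Y$ be a union of Schubert varieties, let $X_v$ be one of its irreducible components, and put $Y'=Y\setminus C_v$. There is a $B$-equivariant exact sequence
\[
0\to\cI_v\to\cO_Y\to\cO_{Y'}\to0.
\]
In particular, $\cO_w$ has a $B$-equivariant filtration whose graded pieces are the $\cI_v$ with $v\le w$, each occurring once.
\end{lem}
\begin{proof}
Since $Y=Y'\cup X_v$, the kernel of $\cO_Y\to\cO_{Y'}$ is the ideal of $Y'\cap X_v$ in $X_v$. This intersection is reduced by Theorem \ref{T:facts}(2), so it equals $\partial X_v$.
\end{proof}

\begin{lem}\label{L:onestep}
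Suppose $w=s_iv$ covers $v$. The action map $\pi:P_i\times^BX_v\to X_w$ satisfies $R\pi_*\cO=\cO_w$. Moreover, $P_i\cdot\partial X_v=X_w\setminus(C_v\cup C_w)$.
\end{lem}
\begin{proof}
If $Z\to X_v$ is a Bott--Samelson resolution, then so is the composite $P_i\times^BZ\to P_i\times^BX_v\to X_w$. The first claim follows by applying Theorem \ref{T:facts}(1) to both.

We have $X_w=P_iC_v\cup P_i\partial X_v$. The set $P_i\partial X_v$ is $P_i$-stable of dimension at most $\ell(v)$. It therefore misses the orbit $P_iC_v=C_v\cup C_w$, which has dimension $\ell(v)+1$.
\end{proof}

\subsection{Equivariant Mutations}

We recall some facts from \cite{Bo}. For $E,M\in D(X)$, let $\mathsf{L}_EM$ be the cone of the evaluation map $\RHom(E,M)\otimes E\to M$. An exceptional collection $(E_r,\dots,E_1)$ generates an admissible subcategory $\cA$, and the projection of $M$ to $\cA^\perp$ is
\[
M\longrightarrow \mathsf{L}_{E_r}\cdots\mathsf{L}_{E_1}M .
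\]
The cone of this map lies in $\cA$, and the projection vanishes if $M\in\cA$.

If $E$ and $M$ lie in $D_H(X)$, then $\RHom(E,M)$ is a complex of $H$-modules, and the evaluation map is a morphism in $D_H(X)$. Thus $\mathsf{L}_EM$ is again an object of $D_H(X)$. Up to isomorphism, its formation commutes with restriction to subgroups and with twisting $M$ by a character. It is unaffected by twisting $E$ by a character.

\section{Weights Along the Bruhat Stratification}\label{S:weights}

In this section we show that the extensions between the sheaves $\cI_w$ have weights of one sign.

Fix a strictly dominant cocharacter $\lambda:\bG_m\to T$. Its fixed points on $X$ are the elements of $W^P$. The tangent space at $z$ has positive weights along $C_z$ and negative weights along $C^z$. In this section, weights are always taken for $\lambda$. We write $V_0$ for the weight zero part of a complex of $\bG_m$-modules $V$.

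\subsection{Localization}

\begin{prop}\label{P:localization}
Let $M\in D_{\bG_m}(X)$, and suppose that $M|_z$ has weights $\le0$ for every $z\in W^P$. Then $\RG(X,M\otimes\cO_w)$ has weights $\le0$, and
\[
\RG(X,M\otimes\cO_w)_0\cong(M|_w)_0.
\]
The same holds with $\cO^w$ in place of $\cO_w$ and $\ge0$ in place of $\le0$.
\end{prop}
\begin{proof}
The second statement is the first one for $B^-$ and $\lambda^{-1}$. Let $f:Z\to X_w$ be a Bott--Samelson resolution and put $M'=f^*M$. Then $\RG(X,M\otimes\cO_w)=\RG(Z,M')$. The smooth projective variety $Z$ has finitely many fixed points, and the fibres of $M'$ at these points have weights $\le0$.

By the theorem of Bia{\l}ynicki-Birula \cite{BB1,BB2}, $Z$ is filtered by closed subsets whose successive differences are the attracting cells $S_y$ of the fixed points $y$. Each $S_y$ is the spectrum of a polynomial ring generated in negative weights, and its normal bundle $N$ has negative weights at $y$. Hence $\RG(Z,M')$ is an iterated extension of the local cohomology complexes of $M'$ along the $S_y$.

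If $S_y$ has codimension $c$, its local cohomology has an exhaustive increasing filtration with graded pieces
\[
\RG\big(S_y,\ M'|_{S_y}\otimes\det N\otimes(\Sym^mN^\vee)^\vee\big)[-c],\qquad m\ge0.
\]
An equivariant perfect complex on $S_y$ is represented by a minimal complex of graded free modules, whose generators form its fibre at $y$. So all these pieces have weights $\le0$. If $c>0$, the factor $\det N$ makes the weights strictly negative.

Only the open cell therefore contributes in weight zero, and its contribution is $(M'|_y)_0$. As $f$ is an isomorphism over $C_w$, the fixed point of the open cell lies over $w$.
\end{proof}

\begin{cor}\label{C:detect}
If $M\in D_{\bG_m}(X)$ satisfies $\RG(X,M\otimes\cI_w)=0$ for all $w$, then $M=0$.
\end{cor}
\begin{proof}
By Lemma \ref{L:filtration}, $\RG(X,M\otimes\cO_w)=0$ for all $w$. If $M\ne0$, its support is closed and invariant, so it contains a fixed point. After twisting by a character, we may assume that the largest weight occurring in the fibres $M|_z$ is zero. If it occurs at $w$, then Proposition \ref{P:localization} gives $\RG(X,M\otimes\cO_w)_0\ne0$, a contradiction.
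\end{proof}

\subsection{Weights of Schubert Sheaves}

\begin{lem}\label{L:local}
Let $v,z\in W^P$.
\begin{enumerate}
\item The fibres $\cO_v|_z$ and $\cI_v|_z$ have weights $\ge0$. The weight zero part of $\cI_v|_z$ is $k$ if $z=v$, and is zero otherwise.
\item The fibre $\cO^v|_z$ has weights $\le0$. Its weight zero part is $k$ if $v\le z$, and is zero otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
The open neighbourhood $zB^-P/P$ of $z$ is $T$-equivariantly isomorphic to $U_z\times C^z$, where $U_z\subset B$ is a unipotent subgroup and the isomorphism is given by the action. On this neighbourhood, a $B$-equivariant sheaf is pulled back from a graded module $Q$ over $k[C^z]$, which is a polynomial ring generated in positive weights. If $Q$ has weights $\ge0$, its minimal free resolution shows that its derived fibre has weights $\ge0$, with weight zero part $Q_0$.

For $\cO_v$, the module $Q$ is $k[X_v\cap C^z]$, and $Q_0$ is $k$ if $z\le v$ and zero otherwise. For $\cI_v$, the module is the ideal of $\partial X_v\cap C^z$ in this ring. It contains a nonzero constant exactly when $z=v$. This proves (1). Statement (2) is the computation for $\cO_v$, with $B^-$ and $\lambda^{-1}$ in place of $B$ and $\lambda$.
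\end{proof}

\begin{prop}\label{P:positivity}
For $v,w\in W^P$, the complex $\RHom(\cI_v,\cI_w)$ has weights $\le0$. Its weight zero part vanishes unless $v\le w$, and it is $k$ if $v=w$.
\end{prop}
\begin{proof}
By Lemma \ref{L:local}(1), Proposition \ref{P:localization} applies to $M=\cI_v^\vee$. Hence $\RHom(\cI_v,\cO_w)$ has weights $\le0$, and its weight zero part is $k$ if $v=w$ and zero otherwise.

By Lemma \ref{L:filtration}, $\cO_w/\cI_w$ is filtered by the $\cI_u$ with $u<w$. Induction on $w$ gives the bound on weights, and the vanishing for $v\not\le w$. When $v=w$, this vanishing shows that the $\cI_u$ with $u<w$ contribute nothing in weight zero, so $\RHom(\cI_w,\cI_w)_0=k$.
\end{proof}

The same estimates recover the duality of \cite{BL,GK}, in the form we need.

\begin{prop}\label{P:duality}
The complex $\RG(X,\cO^v\otimes\cI_w)$ is $k$ if $v=w$, and is zero otherwise.
\end{prop}
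\begin{proof}
Apply Proposition \ref{P:localization} once to $M=\cO^v$ and once to $M=\cO_w$. It shows that $\RG(X,\cO^v\otimes\cO_w)$ has weights both $\le0$ and $\ge0$. By Lemma \ref{L:local}(2), this complex is therefore $k$ if $v\le w$ and zero otherwise.

We now use induction on $w$ and Lemma \ref{L:filtration}. If $v\not<w$, the inductive hypothesis gives $\RG(X,\cO^v\otimes\cO_{\partial X_w})=0$, and the claim follows. If $v<w$, it gives $\RG(X,\cO^v\otimes\cO_{\partial X_w})=k$. The restriction map
\[
\RG(X,\cO^v\otimes\cO_w)\to\RG(X,\cO^v\otimes\cO_{\partial X_w})
\]
is nonzero, because the section $1$ is nonzero at the point $v\in X^v\cap\partial X_w$. So it is an isomorphism, and $\RG(X,\cO^v\otimes\cI_w)=0$.
\end{proof}

\section{Exceptional Objects from Simple Reflections}\label{S:exceptional}

In this section we prove that order ideals give admissible subcategories. Put $\cJ_w=\cI_w^\vee$, so that $\RHom(\cJ_w,M)=\RG(X,M\otimes\cI_w)$.

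\begin{thm}\label{T:admissible}
Let $U\subset W^P$ be an order ideal. Then $\cF_U$ has a full exceptional collection of length $|U|$, and
\[
D(X)=\big\langle\cF_U,\ \langle\cJ_v:v\notin U\rangle\big\rangle .
\]
In particular, both components are admissible.
\end{thm}

Choose an enumeration $w_1,\dots,w_N$ of $W^P$ in which the elements of $U$ come last, and in which $w_s$ precedes $w_r$ whenever $w_s$ covers $w_r$. Define objects of $D_T(X)$ by
\[
E_1=\cJ_{w_1},\qquad E_r=\mathsf{L}_{E_{r-1}}\cdots\mathsf{L}_{E_1}\cJ_{w_r}.
\]
We show in Proposition \ref{P:exceptional} that these objects are exceptional. Theorem \ref{T:admissible} is deduced in Section \ref{S:generation}.

\subsection{Symmetry}

\begin{defn}
An object of $D_T(X)$ is \textbf{$i$-symmetric} if, after a twist by a character of $T$, it is isomorphic to the restriction of an object of $D_{P_i}(X)$.
\end{defn}

Duals of $i$-symmetric objects are $i$-symmetric. By Section \ref{S:prelim}, so is $\mathsf{L}_EM$ when $E$ and $M$ are.

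\begin{lem}\label{L:reflection}
Let $u\in W^P$. If $s_iu$ does not cover $u$, then $\cI_u$ is $i$-symmetric. If $s_iu$ covers $u$, there is a $T$-equivariant exact sequence
\[
0\to\cI_{s_iu}\to M\to\cI_u\to0
\]
in which $M$ is $P_i$-equivariant.
\end{lem}
\begin{proof}
If $s_iuP=uP$, then $X_u$ and $\partial X_u$ are $P_i$-stable, so $\cI_u$ is $P_i$-equivariant. The other two cases concern the two members of a pair $v$, $w=s_iv$ with $w$ covering $v$. Put $\partial'=X_w\setminus(C_v\cup C_w)$, which is closed and $P_i$-stable by Lemma \ref{L:onestep}.

\emph{Case $u=v$.} Let $M$ be the ideal of $\partial'$ in $X_w$. By Lemma \ref{L:filtration}, the maps $\cO_w\to\cO_{\partial X_w}\to\cO_{\partial'}$ have kernels $\cI_w$ and $\cI_v$. This gives the exact sequence.

\emph{Case $u=w$.} Let $Y=P_i\times^BX_v$, with its maps $\pi:Y\to X_w$ and $p:Y\to P_i/B\cong\bP^1$. Let $F$ be the fibre of $p$ over the base point $o$, and let $\Delta=P_i\times^B\partial X_v$. By Lemma \ref{L:onestep}, $\pi(F\cup\Delta)=X_v\cup\partial'=\partial X_w$ and $\pi_*\cO_Y=\cO_w$. Hence $\cI_w$ is the direct image of the ideal of $F\cup\Delta$.

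As $Y$ is locally a product over $\bP^1$, this ideal is $\cI_\Delta\otimes p^*\cO(-o)$, where $\cI_\Delta$ is the ideal of $\Delta$. The sheaf $\cI_\Delta$ is $P_i$-equivariant. Since $G$ is simply connected, $P_i/B$ carries a $P_i$-equivariant line bundle of degree $-1$. As a $T$-equivariant bundle, it differs from $\cO(-o)$ by a character. So $\cI_w$ is $i$-symmetric.
\end{proof}

\subsection{Exceptionality}

\begin{prop}\label{P:exceptional}
For each $r$, the object $E_r$ is $i$-symmetric for every $i$, and $(E_r,\dots,E_1)$ is an exceptional collection in $D(X)$ generating $\langle\cJ_{w_1},\dots,\cJ_{w_r}\rangle$.
\end{prop}
\begin{proof}
We use induction on $r$. Put $w=w_r$ and $\cA=\langle\cJ_{w_1},\dots,\cJ_{w_{r-1}}\rangle$. By the inductive hypothesis, $\mathsf{L}=\mathsf{L}_{E_{r-1}}\cdots\mathsf{L}_{E_1}$ is the projection to $\cA^\perp$. So $E_r\in\cA^\perp$, the objects $E_1,\dots,E_r$ generate the stated category, and
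\begin{equation}\label{E:end}
\RHom(E_r,E_r)\cong\RHom(\cJ_w,E_r)
\end{equation}
as complexes of $T$-modules. It remains to prove that $E_r$ is $i$-symmetric and exceptional.

\paragraph{Step 1: $E_r$ is $i$-symmetric.} The operation $\mathsf{L}$ preserves $i$-symmetric objects, because $E_1,\dots,E_{r-1}$ are $i$-symmetric. By Lemma \ref{L:reflection}, we are done unless $s_iw$ covers $w$. In that case there is a triangle
\[
\cJ_w\to M^\vee\to\cJ_{s_iw}
\]
in $D_T(X)$ with $M^\vee$ $i$-symmetric. The first map extends through the successive cones to a morphism $E_r\to\mathsf{L}M^\vee$ in $D_T(X)$, whose underlying morphism in $D(X)$ is the projection of the first map to $\cA^\perp$. By the choice of enumeration, $\cJ_{s_iw}\in\cA$. So this morphism is an isomorphism, and $E_r$ is $i$-symmetric.

\paragraph{Step 2: $\RHom(E_r,E_r)$ has $\lambda$-weights $\le0$, and its weight zero part is $k$.} We work in $D_{\bG_m}(X)$, and write $(m)$ for the twist by the character of weight $m$. The graded space of morphisms from $\cJ_u(m)$ to $\cJ_v(m')$ in this category is the part of weight $m-m'$ in
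\[
\RHom(\cJ_u,\cJ_v)=\RHom(\cI_v,\cI_u).
\]
Order the objects $\cJ_u(m)$ first by increasing $m$, and then by a total order refining the reverse of the Bruhat order. By Proposition \ref{P:positivity}, they form an infinite exceptional collection: there are no morphisms of any degree from a later member to an earlier one.

Let $\cC\subset D_{\bG_m}(X)$ be the triangulated subcategory generated by the $\cJ_{w_s}(m)$ with $s<r$ and $m\in\bZ$. It contains all twists of $E_1,\dots,E_{r-1}$, so by construction there is a triangle
\[
C\to\cJ_w\to E_r\qquad\text{with }C\in\cC.
\]
The generators of $\cC$ divide into those that come before $\cJ_w=\cJ_w(0)$ and those that come after it. This gives a semiorthogonal decomposition $\cC=\langle\cC_-,\cC_+\rangle$.

There are no morphisms from $\cC_+$ to $\cJ_w$, by the ordering. There are none from $\cC_+$ to $E_r$, since $E_r\in\cA^\perp$. So there are none from $\cC_+$ to $C$, which means that $C\in\cC_-$. Consequently, for $m\ge0$ there are no morphisms from $\cJ_w(m)$ to any shift of $C$. Thus $\RHom(\cJ_w,E_r)$ agrees with $\RHom(\cJ_w,\cJ_w)$ in all weights $m\ge0$. The claim now follows from \eqref{E:end} and Proposition \ref{P:positivity}.

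\paragraph{Step 3: $E_r$ is exceptional.} The $T$-module $\Ext^p(E_r,E_r)$ does not change when $E_r$ is twisted by a character. By Step 1, it therefore extends to a $P_i$-module for each $i$. Its set of $T$-weights is then stable under each $s_i$, and hence under $W$.

Let $\mu$ be one of these weights. Since $G$ is semisimple, $\sum_{x\in W}x\mu=0$. By Step 2, $\langle x\mu,\lambda\rangle\le0$ for every $x$. It follows that $\langle\mu,\lambda\rangle=0$. So $\RHom(E_r,E_r)$ equals its $\lambda$-weight zero part, which is $k$.
\end{proof}

\subsection{Generation}\label{S:generation}

\begin{proof}[Proof of Theorem \ref{T:admissible}]
We first show that the collection $(E_N,\dots,E_1)$ is full. Let $M$ be a $T$-equivariant line bundle, and put $M'=\mathsf{L}_{E_N}\cdots\mathsf{L}_{E_1}M\in D_T(X)$. Then $\RG(X,M'\otimes\cI_w)=\RHom(\cJ_w,M')=0$ for all $w$, so $M'=0$ by Corollary \ref{C:detect}. Hence the admissible subcategory generated by the collection contains all powers of an ample line bundle, and it equals $D(X)$.

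Now put
\[
\cK_r=\langle\cJ_{w_1},\dots,\cJ_{w_r}\rangle^\perp=\langle E_N,\dots,E_{r+1}\rangle.
\]
We claim that $\cK_r$ is generated by $\cO^{w_{r+1}},\dots,\cO^{w_N}$. This holds for $r=N$, and we use descending induction.

By Proposition \ref{P:duality}, $\cO^{w_r}$ lies in $\cK_{r-1}=\langle\cK_r,E_r\rangle$. Since $E_r$ and $\cJ_{w_r}$ differ by an object of $\langle\cJ_{w_1},\dots,\cJ_{w_{r-1}}\rangle$, the same proposition gives
\[
\RHom(E_r,\cO^{w_r})=\RHom(\cJ_{w_r},\cO^{w_r})=k.
\]
So there is a triangle $E_r\to\cO^{w_r}\to K$ with $K\in\cK_r$. It shows that $\cK_r$ and $\cO^{w_r}$ generate $\cK_{r-1}$, proving the claim. The theorem is the case $r=N-|U|$.
\end{proof}

\section{Admissible Hulls of Schubert Varieties}\label{S:hulls}

In this section we show that Theorem \ref{T:admissible} accounts for all admissible subcategories generated by Schubert varieties, and we deduce Theorem B.

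\begin{thm}\label{T:hull}
Let $S\subset W^P$, and let $U$ be the order ideal it generates. Then $\cF_U$ is the smallest admissible subcategory of $D(X)$ containing $\cF_S$. In particular, $\cF_S$ is admissible if and only if $S=U$.
\end{thm}

\subsection{Translates of Schubert Varieties}

The first lemma is a special case of the rigidity theorem of \cite{KO}. We include the short proof.

\begin{lem}\label{L:stable}
Every admissible subcategory $\cA\subset D(X)$ is stable under $G$.
\end{lem}
\begin{proof}
Projecting a generator of $D(X)$ gives generators $A$ of $\cA$ and $A'$ of $\cA^\perp$. By semicontinuity, the set
\[
\Omega=\{g\in G:\RHom(g_*A,A')=0\}
\]
is open, and it contains the identity. It consists of the $g$ with $g_*\cA\subset\cA$, so it is closed under products. A nonempty open subset $\Omega$ of a connected group satisfies $\Omega\cdot\Omega=G$. Hence $\Omega=G$.
\end{proof}

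\begin{lem}\label{L:sweep}
Let $M\in D(X)$ and $u\le_Lw$. If $\RG(X,g_*\cO^w\otimes M)=0$ for all $g\in G$, then $\RG(X,g_*\cO^u\otimes M)=0$ for all $g\in G$.
\end{lem}
\begin{proof}
We may assume that $w=s_iu$ covers $u$. The hypothesis is inherited by every translate of $M$, so it suffices to prove the conclusion for $g=1$.

Let $P_i^-\supset B^-$ be the opposite minimal parabolic subgroup, and let $Y=P_i^-\times^{B^-}X^w$. By Lemma \ref{L:onestep} for $B^-$, the action map $\pi:Y\to X^u$ satisfies $R\pi_*\cO_Y=\cO^u$. The projection $p:Y\to\bP^1$ is flat and proper, and $\pi$ identifies its fibres with translates of $X^w$. By base change, every fibre of $Rp_*\pi^*M$ vanishes. Hence $\RG(X,\cO^u\otimes M)=\RG(Y,\pi^*M)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:hull}]
The category $\cF_U$ is admissible by Theorem \ref{T:admissible}. Let $\cA$ be any admissible subcategory containing $\cF_S$, and let $u\le_Lw$ with $w\in S$. By Lemma \ref{L:stable}, $g_*\cO^w\in\cA$ for every $g$. So for $M\in{}^\perp\cA$ we have
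\[
\RG(X,g_*\cO^w\otimes M^\vee)=\RHom(M,g_*\cO^w)=0.
\]
Lemma \ref{L:sweep} gives $\RHom(M,\cO^u)=0$. Thus $\cO^u\in({}^\perp\cA)^\perp=\cA$, and $\cF_U\subset\cA$.

If $\cF_S$ is admissible, it follows that $\cO^u\in\cF_S$ for all $u\in U$. By Proposition \ref{P:duality}, the functor $\RG(X,-\otimes\cI_u)$ vanishes on $\cF_S$ when $u\notin S$, and it does not vanish on $\cO^u$. Therefore $S=U$.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{C:vanishing}
We have $\RG(X,g_*\cO^w\otimes\cI_v)=0$ for all $g\in G$ if and only if $v\not\le_Lw$.
\end{cor}
\begin{proof}
Let $U=\{u:u\le_Lw\}$. By Theorem \ref{T:admissible} and Lemma \ref{L:stable}, every translate of $\cO^w$ lies in $\cF_U$. If $v\notin U$, the vanishing follows from Proposition \ref{P:duality}. If $v\in U$ and the vanishing held for all $g$, then Lemma \ref{L:sweep} would give $\RG(X,\cO^v\otimes\cI_v)=0$, contrary to the same proposition.
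\end{proof}

\begin{cor}\label{C:chow}
Let $\cF_{\le j}$ be the category generated by the Schubert sheaves of codimension at most $j$, and put $\cL_j=\cF_{\le j}\cap{}^\perp\cF_{\le j-1}$. Then $D(X)=\langle\cL_0,\dots,\cL_n\rangle$, and this decomposition does not depend on the Borel subgroup defining the Schubert varieties. Sending the component of $\cO^w$ in $\cL_j$ to $[X^w]$, for $\ell(w)=j$, defines an isomorphism $K_0(\cL_j)\cong\CH^j(X)$.
\end{cor}
\begin{proof}
The sets $\{w:\ell(w)\le j\}$ are order ideals, so each $\cF_{\le j}$ is admissible. It is $G$-stable by Lemma \ref{L:stable}, and all Borel subgroups are conjugate. By Proposition \ref{P:duality}, the generators of $\cF_{\le j}$ have linearly independent classes, so they form a basis of $K_0(\cF_{\le j})$. Hence $K_0(\cL_j)=K_0(\cF_{\le j})/K_0(\cF_{\le j-1})$ has a basis given by the $\cO^w$ with $\ell(w)=j$.
\end{proof}

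\begin{cor}\label{C:selfdual}
Let $X=G/B$, let $w_0\in W$ be the longest element, and let $U$ be an order ideal. Then
\[
D(X)=\langle\cF_U,\ \cF_{w_0(W\setminus U)}\otimes L\rangle.
\]
\end{cor}
\begin{proof}
By Theorem \ref{T:facts}(3) and Grothendieck duality, $\cJ_v$ is a shift of $\cO_v\otimes L$. The category $\langle\cJ_v:v\notin U\rangle$ is admissible, hence $G$-stable. Translating its generators by $w_0$, we find that it is generated by the sheaves $\cO^{w_0v}\otimes L$ with $v\notin U$. The result now follows from Theorem \ref{T:admissible}.
\end{proof}

\begin{ex}
On $\bP^n$, the Koszul complexes of linear subspaces give $\cF_{\le j}=\langle\cO(-j),\dots,\cO\rangle$, so we recover Beilinson's decomposition. On a Grassmannian, $\le_L$ is containment of Young diagrams. The smallest admissible subcategory containing the Schubert sheaf of a diagram $\nu$ therefore has a full exceptional collection whose length is the number of diagrams contained in $\nu$.
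\end{ex}

\begin{ex}
The two orders already differ on $SL_3/B$. The sets $\{e,s_1,s_2s_1\}$ and $\{e,s_1,s_1s_2\}$ are both chains in the Bruhat order, and neither is closed under it. The first is an order ideal for $\le_L$, and it generates the pullback of $D(\bP^2)$. The second is not, so the category it generates is not admissible. Its admissible hull is obtained by adding the Schubert divisor $X^{s_2}$.
\end{ex}

\end{document}
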